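\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\sP}{\mathsf P}\newcommand{\sQ}{\mathsf Q}\newcommand{\sH}{\mathsf H}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\square$\par\medskip}

\begin{document}

\title{Universal quantum computation by the uniform\\ Heisenberg model on the square lattice}
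\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the computational power of the spin-$1/2$ Heisenberg model on the square lattice with equal
nearest-neighbour couplings and no external field. We prove that every quantum circuit can be executed by preparing a
product state, letting it evolve for a polynomial time, and measuring the spins of one rectangle in a fixed basis. The
dynamics of this single Hamiltonian is therefore BQP-complete, and so is the estimation of the energy of a rectangle
after a quench. In two dimensions this lowers the local dimension of a universal translation invariant
nearest-neighbour Hamiltonian from ten to the least possible value, two. The computation is carried by a dilute gas of
magnons which move at almost the maximal velocity. They are guided by a weak spin texture and interact through
two-body collisions. The loss of coherence caused by the texture is controlled by a local smoothing estimate for the
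exact many-body evolution.
\end{abstract}

\section{INTRODUCTION}

The time evolution of interacting spins can be simulated efficiently on a quantum computer~\cite{Lloyd}, whereas the
known classical methods in general need exponential resources. To show that this difficulty is intrinsic to a given
model, one proves that the model can itself perform any quantum computation. Its dynamics is then complete for the class
BQP of problems solvable in quantum polynomial time.

A strong form of this property is possessed by Hamiltonian quantum cellular automata. Here the Hamiltonian is fixed,
time independent and translation invariant, and the program is written into an initial product state. Such automata with
nearest-neighbour interaction were constructed by Vollbrecht and Cirac~\cite{VC}, Kay~\cite{Kay}, and Nagaj and
Wocjan~\cite{NW}. They are defined on a chain, and hence, row by row, on the square lattice. The smallest local
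dimension that we know of, on either lattice, is the value ten of~\cite{NW}, whose rules are still in use~\cite{Lyu}.
Smaller dimensions have been reached with interactions among more than two sites~\cite{JW,WL} or without translation
invariance~\cite{CL,Janzing,LT}. Wei and Liang~\cite{WL} survey the problem of the least local dimension on a chain. In
all these works the interaction is designed for the purpose.

For the usual models of magnetism, universality is known when the Hamiltonian depends on the circuit. The exchange
interaction is universal if the couplings vary in time~\cite{DiV} or from bond to bond~\cite{CMP}. Childs, Gosset and
Webb~\cite{CGW} showed that collisions of wave packets are universal for a large class of interacting particles on a
graph which encodes the circuit (see also~\cite{BHST,TGLS}). Recently Arunachalam et al.~\cite{ABC} moved the program
into a Slater determinant of wave packets which scatter on a specially designed impurity. Uniform Ising interactions
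lead to sampling problems which are believed to be hard~\cite{GWD,BV}, but these interactions commute and their local
observables are easy to compute.

In the present paper we prove universality for the Hamiltonian
\begin{equation}\label{H}
H=\frac12\sum_{\langle x,x'\rangle\subset\mathbb Z^2}(1-\vec\sigma_x\cdot\vec\sigma_{x'}),
\end{equation}
which has no parameters. The input is a product of single-spin states, and there is no control or measurement during
the evolution. This determines the least local dimension of a universal nearest-neighbour automaton in two dimensions.
It also shows that, unless BQP${}={}$BPP, no efficient classical algorithm computes nearest-neighbour correlations
of~(\ref{H}) after a general product state quench to inverse polynomial accuracy.

Let us describe the construction. The dynamics of a dilute gas reduces to a succession of two-body scattering matrices.
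This is familiar from the low density limit for a test particle~\cite{Dumcke,Pechen}, and it is the source of the
two-qubit gates in~\cite{CGW}. To use it for~(\ref{H}) one has to overcome three difficulties.

1) A product state cannot contain an extended wave packet with exactly one magnon. We encode each qubit in a cat state
of a random number of magnons, in analogy with coherent state encodings in optics~\cite{Ralph}.

2) Magnons in the plane usually miss each other, and there is no graph to guide them. We guide them by the Berry
connection~\cite{DBCL} of a slowly varying spin texture. In a narrow guide two magnons reflect completely, as atoms do
in the Tonks--Girardeau regime~\cite{Girardeau,Olshanii}.

3) The texture is itself a dilute Bose gas of long magnons. It scatters the guided magnons weakly~\cite{Dyson}, but the
time integral of the norm of the scattering term diverges in our limit. We let the guided magnons move at the maximal
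velocity, so that the products of scattering can only fall behind. This yields a many-body version of Kato's local
smoothing estimate~\cite{Kato}. Monotone observables of a related kind were used in~\cite{FLS} to bound the speed of
particle transport.

The paper is organized as follows. Section~2 states the main theorem. In section~3 a circuit is reduced to collisions in
a randomly occupied gas. In sections~4 and~5 these collisions are realized by magnons in an external potential. In
section~6 the potential is replaced by a texture. Section~7 contains the smoothing estimate, and section~8 completes the
proof.

\section{THE MODEL AND THE MAIN THEOREM}

We write $\ket0$ for an up spin and $\ket1$ for a flipped spin, or magnon. For $R\subset\mathbb Z^2$ let $H_R$ be the
part of~(\ref{H}) with bonds inside $R$. Circuits consist of Hadamard, $\pi/8$ and controlled-$Z$ gates, act on
$\ket{0\dots0}$, and accept if a measurement of the first qubit gives $1$.

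\begin{theorem}\label{main}
There is a deterministic classical algorithm with the following property. Given a circuit of size $n$ with acceptance
probability $p$, and $\epsilon>0$, it runs in time ${\rm poly}(n,1/\epsilon)$ and outputs a square
$Q\subset\mathbb Z^2$, a rectangle $R\subset Q$, positive integers $T,N\le{\rm poly}(n,1/\epsilon)$, and a product
$\Psi$ of single-spin states on $Q$, such that in the state $e^{-iTH_Q}\Psi$:

(i) the probability that a measurement of the operators $\sigma^z_x$ finds at least one flipped spin in $R$ differs from
$p$ by at most $\epsilon$;

(ii) the expectation of $H_R/(2N)$ differs from $p$ by at most $\epsilon$.

\noindent The same holds with periodic boundary conditions on $Q$.
\end{theorem}

\begin{corollary}
Let $Q$, $R$, a product state and a time be given, the time in unary. It is BQP-complete to decide whether the
probability in (i) is at least $2/3$ or at most $1/3$. It is also BQP-complete to decide whether $\langle H_R\rangle$
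lies above the larger or below the smaller of two given thresholds at distance at least $1$. Estimating
$\langle\vec\sigma_x\cdot\vec\sigma_{x'}\rangle$ on one bond to inverse polynomial accuracy is BQP-hard under polynomial
time Turing reductions.
\end{corollary}
\begin{proof}
Membership in BQP follows from~\cite{Lloyd}, and hardness from Theorem~\ref{main}. For the last statement one sums over
the bonds of $R$.
\end{proof}

\begin{remark}
Since $H$ is real, complex conjugation of $\Psi$ gives the same results for the antiferromagnet $-H$.
\end{remark}

Until the last step of the proof we work on $\mathbb Z^2$, in the Hilbert space spanned by the configurations with
finitely many magnons. The vacuum is $\Omega$, and $a_x=\ket0\bra1_x$, $n_x=a_x^+a_x$, $\cN=\sum n_x$. All vectors
below lie in the domain of every power of $\cN$. This domain is preserved by $e^{-itH}$ and by spin rotations with
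square summable angles, which justifies the differentiations.

A bond is $b=(x,x')$ with $x'=x+e_1$ (horizontal) or $x'=x+e_2$ (vertical). If $P_b$ exchanges the two spins and
$S=\ket{01}-\ket{10}$, then
\[
H=\sum_b(1-P_b)=\sum_b\ket S\bra S_b=H^h+H^v,
\]
where the superscripts select horizontal and vertical bonds. On one magnon $H=-\Delta$, so the horizontal velocity has
its maximum $2$ at momentum $\pi/2$. The current through a bond is
\[
j_b=i(a_{x'}^+a_x-a_x^+a_{x'})=i(n_{x'}-n_x)P_b .
\]
For a horizontal bond one also has
\begin{equation}\label{current}
j_b=n_x+n_{x'}-D_x^+D_x,\qquad D_x:=a_{x+e_1}-ia_x .
\end{equation}
We often use the following consequence of the Cauchy--Schwarz inequality. If the vectors $\chi_b$ contain at most $m$
magnons, and every configuration of $\chi_b$ has a magnon on $b$, then
\begin{equation}\label{orth}
\Big\|\sum_b\chi_b\Big\|^2\le4m\sum_b\|\chi_b\|^2 .
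\end{equation}

Let us fix the scales. The basic parameter is a large integer $k={\rm poly}(n,1/\epsilon)$, and $\delta=k^{-80}$. Three
further parameters $A$, $\lambda^{-1}$, $L$ are fixed powers of $k$, chosen sufficiently large in this order. We put
\[
T=L^2,\qquad w=(AL^2)^{1/3},\qquad \ell=10Aw .
\]
The letter $C$ denotes absolute constants. We write $X\lesssim Y$, or $X=\tO(Y)$, if $|X|\le k^CY$ for large $k$, with
an exponent which \emph{does not depend on the choice of $L$}. Thus $A,\lambda^{-1},\log L\lesssim1$ and
$L^{2/3}\le w\le\ell\lesssim L^{2/3}$. The symbol $o(1)$ means $\tO(L^{-a})$ with a fixed $a>0$. The choice of $L$ makes
such a quantity smaller than any prescribed power of $1/k$. A smooth function is called \emph{admissible} if the radius
of its support and the supremum of each of its derivatives are $\tO(1)$.

\section{COMPUTATION BY COLLISIONS}

In this section $X,Y,Z$ are the Pauli matrices of an abstract qubit. Put $\ket\pm=(\ket0\pm i\ket1)/\sqrt2$ and
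$Z(\theta)=Z\cos\theta+X\sin\theta$, so that
\begin{equation}\label{flip}
Z(\theta)\ket\pm=e^{\pm i\theta}\ket\mp .
\end{equation}
For commuting self-adjoint involutions $O,O'$ let $\Lambda(O,O')=(1+O+O'-OO')/2$. On a commuting family this gate is
multiplicative in each argument.

We first consider qubits which move along straight lines $q=q_0+vs$, where $s$ is time, and interact only where two
lines cross. Any two of them meet at most once.

\begin{lemma}\label{lines}
The circuit can be efficiently converted into $B=O(n)$ lines with integer intercepts and velocities $0,\pm1,\pm2$, each
carrying a qubit in the state $\ket+$, and $O(B)$ gates $\Lambda(Z(\theta),Z(\theta'))$ placed at crossings in a time
interval $[1,s_*-1]$, $s_*=O(n^2)$. Gates which share a line are at least one time unit apart, and all intercepts are at
most $3s_*$ in modulus. At time $s_*$ a distinguished line of velocity $0$ is at distance at least $1$ from all others,
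and its qubit is found in $\ket-$ with probability $p$.
\end{lemma}
\begin{proof}
Add a qubit $0$ in the state $\ket+$, as in the reduction to real gates~\cite{RG}. The operator
$\Lambda(Z_0,Z_a)e^{i\theta Y_0}\Lambda(Z_0,Z_a)=e^{i\theta Y_0Z_a}$ then acts as $e^{i\theta Z_a}$. Hence rotations
$e^{i\theta Y}$ and controlled-$Z$ gates give all one-qubit gates, and we may assume that the input is
$\ket{+\dots+}$ and that the output is read in the basis $\ket\pm$. Commute the rotations to the end, where they do not
affect the measurement. Only gates $\Lambda(Z_a(\theta),Z_b(\theta'))$ remain. Place the qubits on the lines
$q=1,\dots,m$.

We implement each gate by gate teleportation (cf.~\cite{EJPP}) without measurement. Let $a<b$, and abbreviate the two
involutions to $Z_a,Z_b$. Introduce four new lines
\[
r:\ q=s,\qquad r':\ q=2s,\qquad l:\ q=2m+2-s,\qquad l':\ q=3m+2-2s,
\]
and apply, in the order of reading, the gates
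\[
\begin{array}{llll}
\Lambda(X_r,X_{r'}),&\Lambda(Z_a,X_r),&\Lambda(Z_r,Z_b),&\Lambda(Z_{r'},Z_b),\\
\Lambda(X_l,X_{l'}),&\Lambda(X_r,X_l),&\Lambda(Z_l,Z_a),&\Lambda(Z_{l'},Z_a).
\end{array}
\]
The corresponding crossing times are $0,a,b,b/2$ and $m,m+1,2m+2-a,(3m+2-a)/2$. The chronological order differs from
the written one only by exchanges of commuting gates, and the times on each line are at least $1$ apart.

After the first gate the state satisfies $Z_rZ_{r'}=1$, and after the second $Z_rZ_{r'}=Z_a$. The next two gates
therefore act as $\Lambda(Z_a,Z_b)$. In the same way the last two gates act as $\Lambda(X_r,Z_a)$, which cancels the
second gate. The result is $\Lambda(Z_a,Z_b)$ on the data, with the four new qubits left in a fixed state. Finally,
shift the construction for the $j$th gate in time by $j(3m+3)$, and let $s_*$ be the first unused multiple of $3m+3$.
\end{proof}

We assume $k\ge B^2$ and pass to randomly occupied lines, which we call \emph{slots}. A slot has the state space
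$\mathbb C\ket\emptyset\oplus\mathbb C^2$ and the initial state
\begin{equation}\label{slot}
\sqrt{1-\mu}\,\ket\emptyset+\sqrt\mu\,\ket+,\qquad\mu=k^{-12}.
\end{equation}
At a crossing of two slots we allow only the identity or a gate
\begin{equation}\label{gate}
1-2\ket{e\otimes e}\bra{e\otimes e},\qquad e\in\mathbb C^2,\quad\|e\|=1 .
\end{equation}
Number the five velocities by $c=0,\dots,4$, with velocity zero last. Replace every line of class $c$ by a \emph{train}
of $k^{18+c}$ parallel slots at distance at most $1/10$ from it. The total number of slots is $J\le Bk^{22}$. Put
$N=k^{10}$.

\begin{lemma}\label{trains}
The gates can be chosen so that the final number $\nu$ of slots of the distinguished train in the state $\ket-$
satisfies
\[
{\rm Prob}(\nu>0)=p+O(k^{-1/2}),\qquad\mathbb E\nu=N\big(p+O(k^{-1/2})\big).
\]
\end{lemma}
\begin{proof}
The set of occupied slots is conserved, so we may condition on it. The number $N_a$ of occupied slots of train $a$ has
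mean $\bar N_a=k^{6+c}$ and standard deviation at most $k^5$. It vanishes with exponentially small probability. Encode
the qubit of line $a$ by $\ket\pm\mapsto\ket\pm^{\otimes N_a}$. At all crossings of trains $a$ and $b$ apply
$\Lambda(Z(\phi),Z(\phi))$, which has the form~(\ref{gate}). By~(\ref{flip}) and multiplicativity, the product of these
gates preserves the code and acts on it as $\Lambda(Z(N_a\phi),Z(N_b\phi))$. Such products for different gates on the
same line do not overlap in time.

The trains have different velocities, so we may assume $\bar N_b\ge k\bar N_a$. For given
$\theta,\theta'\in[0,2\pi)$ choose $\phi$ with $\bar N_b\phi\equiv\theta'$ modulo $2\pi$ and
$|\bar N_a\phi-\theta|\le\pi/k$. Since $|\phi|\le Ck^{-6}$, the encoded gate differs from
$\Lambda(Z(\theta),Z(\theta'))$ by $O(1/k)$ in the root mean square. At all other crossings apply the identity. The
total error is $O(B/k)$.
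\end{proof}

Choose the intercepts of the slots one after another from a grid of mesh $1/(CJ^3)$. At each step only $O(J^3)$ values
would make two slots or two crossing times coincide, or would put a crossing at time $0$ or $s_*$. We avoid these
values, and then divide $q$ and $s$ by $s_*$. The slots become $q=q_j+v_js$, $0\le s\le1$, with $|q_j|\le4$. For some
$d_0\ge k^{-C}$, parallel slots are at least $d_0$ apart, and so are any two of the crossing times and the times $0,1$.

\section{ONE MAGNON IN AN EXTERNAL POTENTIAL}

A slot will be a wave packet in the coordinate $x_1$. Its qubit will be stored in the dependence on $\eta=x_2/L$, and
the time of section~3 will be $s=t/T$. In this section and the next one we add to $H$ a potential
\begin{equation}\label{U}
U(t)=T^{-1}\sum_xV(x_2/L,t/T)\,n_x .
\end{equation}

Fix an explicit smooth even function $\zeta$, nonincreasing on $\mathbb R_+$, equal to $1$ on $[-1/2,1/2]$ and to $0$
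outside $[-1,1]$. Let $f_j(t,x_1)$ be the normalized solution of the free Schr\"odinger equation on $\mathbb Z$ whose
Fourier transform at $t=0$ is proportional to $\zeta(w(\theta-\theta_j))e^{-i\theta Awq_j}$. Here
$\theta_j\in(0,\pi/2)$ is defined by $2\sin\theta_j=2+(v_j-3)A^2/w^2$. On the Fourier support, $\pi/2-\theta$ lies
between $A/(2w)$ and $3A/w$. The centre of the packet is
\[
\bar x_j(t)=2t+Aw\big(q_j+(v_j-3)t/T\big).
\]
The second derivative of the dispersion relation is $O(A/w)$ on this support, and $T=w^3/A$. Differentiation of the
Fourier transform therefore gives, for every $m$,
\begin{equation}\label{moments}
\big\|\big((x_1-\bar x_j(t))/w\big)^mf_j(t)\big\|\le C_m,\qquad0\le t\le T .
\end{equation}
We cut $f_j$ off smoothly to the moving \emph{strip} $|x_1-\bar x_j(t)|\le2A^{1/2}w$. By~(\ref{moments}) with a large
fixed $m$, this changes $f_j$ and its time derivative by $O(L^{-10})$. All strips lie in the \emph{slab}
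$|x_1-2t|\le\ell$.

Take $A^{1/2}\ge100/d_0$. The \emph{window} of a crossing at $s=s_c$ is the interval $|s-s_c|\le10A^{-1/2}$. The windows
are separated by at least $d_0/2$. Two strips are disjoint and not adjacent except during their own window.

For the transverse motion put $\gamma(\eta)=\exp(k\zeta(\eta/\lambda))$ and $V_0=\gamma''/\gamma$. Define unit vectors
in $L^2(\mathbb R)$ by
\[
u_0\propto\gamma-1,\qquad u_1\propto\zeta(\lambda\eta-3),\qquad u_2\propto\zeta(\lambda\eta-6),
\]
and let $\cU$ be their span. These functions and $V_0$ are admissible, and the supports of the $u_i$ are disjoint. The
mode $u_0$ is narrow and lies in the guide $V_0$. The modes $u_1,u_2$ are wide and free. Since
$(-\partial_\eta^2+V_0)(\gamma-1)=-V_0$ and $\|\gamma-1\|$ is exponentially large in $k$,
\begin{equation}\label{static}
\|(-\partial_\eta^2+V_0)u_i\|\le C\lambda^2,\qquad i=0,1,2 .
\end{equation}
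A function $u(\eta)$ is identified with the lattice function $L^{-1/2}u(x_2/L)$. If the Sobolev norms are $\tO(1)$, this
changes scalar products by $o(1)$, and $\Delta u=T^{-1}\partial_\eta^2u+\tO(L^{-4})$ in $\ell^2$.

\begin{lemma}\label{control}
Let $G$ be a self-adjoint operator on $\cU$ with $\|G\|\le\pi$, and let $d_0/2\le d\le1$. There is a real admissible
potential $V$ on $\mathbb R\times[0,d]$ such that the propagator of $-\partial_\eta^2+V(\eta,s)$ over $[0,d]$ differs on
$\cU$ from $e^{-iG}$ by at most $\delta$.
\end{lemma}
\begin{proof}
Extend $G$ by zero, put $\hat p=-i\partial_\eta$, and write
\[
G=\iint\hat G(\alpha,\beta)e^{i(\alpha\eta+\beta\hat p)}d\alpha\,d\beta,\qquad
\hat G(\alpha,\beta)=\frac1{2\pi}{\rm Tr}\,\big(Ge^{-i(\alpha\eta+\beta\hat p)}\big).
\]
Each Schwartz seminorm of $\hat G$ is $\tO(1)$. Let $m$ be an even integer and $\omega=\pi m/d$. Following the inversion
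formula of homodyne tomography~\cite{VR}, take the potential $\omega^2\eta^2+V_1$ with the real function
\[
V_1(\eta,s)=\frac1m\int_{\mathbb R}|\theta|\,\hat G(\theta\cos2\omega s,\,\theta\omega^{-1}\sin2\omega s)\,
e^{i\theta\eta}d\theta .
\]
The oscillator $\hat p^2+\omega^2\eta^2$ has the propagator $-1$ over the period $\pi/\omega$, and it evolves $\eta$ into
$\eta(s)=\eta\cos2\omega s+\omega^{-1}\hat p\sin2\omega s$. In polar coordinates one finds
\[
\int_0^{\pi/\omega}V_1(\eta(s),s)\,ds=\frac Gm,\qquad\int_0^{\pi/\omega}\|V_1(\cdot,s)\|_\infty ds\le\frac{\|\hat G\|_1}m .
\]
By the Dyson series, the propagator over $m$ periods is $e^{-iG}+O(\|\hat G\|_1^2/m)$. The error is below $\delta/2$ for
some $m=\tO(1)$.

It remains to cut off the potential. The oscillator evolves $\eta$ and $\hat p$ linearly, and a commutator with $V_1$
lowers the degree of a polynomial in $\eta,\hat p$. Induction on the degree gives $\|\eta^a\hat p^bu(s)\|\lesssim1$ for
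solutions which start from unit vectors in $\cU$. Multiplication of the potential by $\zeta(\eta/\varrho)$ therefore
causes an error $\tO(1/\varrho)$, which is below $\delta/2$ for some $\varrho=\tO(1)$.
\end{proof}

\section{COLLISION OF TWO MAGNONS}

The following properties will be needed when the potential is replaced by a texture.

\begin{definition}
A vector $\varphi$ with $\|\varphi\|\le C$ is regular at time $t$ if it contains at most $J$ magnons, all in the slab,
and
\begin{gather*}
\ip\varphi{H^v\varphi}\lesssim L^{-2},\qquad\sup_x\|a_x\varphi\|^2\lesssim L^{-5/3},\\
\sum_x\|D_x\varphi\|^2+\sum_b\|a_xa_{x'}\varphi\|^2\lesssim L^{-4/3}.
\end{gather*}
\end{definition}
A one-magnon vector $f_ju$ is regular if $\|u\|=1$ and the Sobolev norms of $u$ are $\tO(1)$.

\begin{lemma}\label{collision}
Let $f,f'$ be the packets which cross in a given window, let $V=V_0$ in this window, and let
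$u,u'\in\{u_0,u_1,u_2\}$. There are regular two-magnon vectors $F(t)$, supported in the union of the two strips, with
\[
\|(i\partial_t-H-U)F\|\le\delta/T
\]
in the window. At the beginning of the window $F$ is within $\delta$ of $a^+(fu)a^+(f'u')\Omega$. At the end it is within
$\delta$ of $\pm a^+(fu)a^+(f'u')\Omega$, with the minus sign exactly when $u=u'=u_0$.
\end{lemma}
\begin{proof}
We use the packets without cutoffs until the last step.

\emph{Step 1: relative coordinates.} A two-magnon vector is a symmetric function $F(x,x')$ which vanishes for $x=x'$.
Put $r=x_1-x_1'$, $\bar x=(x_1+x_1')/2$, $y=x_2$, $y'=x_2'$, and write
\[
F=\int e^{iK\bar x-it(4-2c)}G(t,r,y,y')\,dK,\qquad c=2\cos(K/2).
\]
For the momenta $K$ which occur, $c$ is comparable to $A/w=w^2/L^2$. Let $\chi$ be the indicator of the contact set
$\{r=\pm1,\ y=y'\}$, on which two horizontal jumps are blocked. The equation for $G$ is $i\partial_tG=\sH G$, where
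\[
\sH=\sP-T^{-1}-2\chi,\qquad\sP=-c\Delta_r+H^v+U(y)+U(y')+T^{-1}.
\]
Here $\Delta_r$ is compressed to functions which vanish on the diagonal $r=0$, $y=y'$. At the cost of an error
$\tO(L^{-4})$ we take $U(y)=(\Delta\gamma)(y)/\gamma(y)$, where $\gamma(y)$ stands for $\gamma(y/L)$.

The positive function $\Gamma=\gamma(y)\gamma(y')$ satisfies $(H^v+U(y)+U(y'))\Gamma\ge0$. Indeed, the left side equals
$(\gamma(y)-\gamma(y'))^2$ on vertically adjacent pairs and vanishes elsewhere. The ground state representation gives
\begin{equation}\label{gsr}
\ip G{\sP G}\ge c\|\nabla_rG\|^2+T^{-1}\|G\|^2+\sum\Gamma_-\Gamma_+|\nabla(G/\Gamma)|^2 .
\end{equation}
The sum runs over the allowed vertical jumps, and $\Gamma_\pm$ are the values at the ends of a jump. Put
$\|G\|_+^2=\ip G{\sP G}+\|\chi G\|^2$ and let $\|\cdot\|_-$ be the dual norm. Then
\begin{equation}\label{norms}
\|G\|\le L\|G\|_+,\quad\|G\|_-\le L\|G\|,\quad\|\nabla_rG\|\le\frac{CL}w\|G\|_+,\quad\ip G{H^vG}\lesssim\|G\|_+^2 .
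\end{equation}

\emph{Step 2: an invertible operator.} The attraction $-2\chi$ produces bound states, and $\sH$ is not positive. Let
$\tau$ translate both $y$ and $y'$ by one, and put
\[
\sQ=\sP-\chi\,(2+C_0|\tau-1|^2).
\]
We claim that for a suitable absolute constant $C_0$
\begin{equation}\label{inverse}
\|\sQ^{-1}\rho\|_+\le C\|\rho\|_- .
\end{equation}
For a function $\beta$ on the contact set let $E\beta$ equal $\beta(r,y)(1-|y-y'|/m)_+$ for $r=\pm1$ and zero otherwise.
Then $\ip{E\beta}{\sP E\beta}\le(C/m+m\,o(1))\|\beta\|^2+Cm\|(\tau-1)\beta\|^2$. Fix $m$, and then $C_0$, so that this
is at most $\frac12\|\beta\|^2+\frac12C_0\|(\tau-1)\beta\|^2$. As in the method of $T$-coercivity~\cite{BCZ}, we test
with a function whose sign is reversed on the contact set. For $\beta=\chi G$,
\[
{\rm Re}\,\ip{G-2E\beta}{\sQ G}\ge\tfrac12\ip G{\sP G}-2\ip{E\beta}{\sP E\beta}+2\|\beta\|^2+C_0\|(\tau-1)\beta\|^2
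\ge\tfrac12\|G\|_+^2 .
\]
Since $\|G-2E\beta\|_+\le C\|G\|_+$ and $\sQ$ is self-adjoint, (\ref{inverse}) follows.

\emph{Step 3: a trace inequality in the guide.} Let $I=\{|y|\le2\lambda L\}$ and $I_0=\{|y|\le\lambda L/2\}$. We claim
that
\begin{equation}\label{trace}
\sum_{y,y'\in I}|G(0,y,y')|^2\le C\lambda\log L\,\frac{L^2}w\,\|G\|_+^2 .
\end{equation}
The function $\gamma$ is constant on $I_0$. For fixed $y'\in I_0$ apply Lemma~\ref{point} of the Appendix in the
rectangle $1\le r\le\lambda w$, $y\in I_0$. It bounds $|G(r,y,y')-G(1,y',y')|^2$ by $C(L/w)\log L$ times the part
of~(\ref{gsr}) which belongs to this rectangle. Summation over $y,y'\in I_0$ gives the bound~(\ref{trace}) for the sum
over $I_0^2$ in each layer $1\le r\le\lambda w$.

On the path from $y_0\in I_0$ to $y\in I$ one has $\gamma\ge\gamma(y)$. Hence
\[
|G(r,y,y')|\le|G(r,y_0,y')|+\sum_{\rm path}(\Gamma_-\Gamma_+)^{1/2}|\nabla(G/\Gamma)| .
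\]
Square this, average over $y_0$, and repeat the argument for $y'$. The sum over $I^2$ in a layer is at most $C$ times
the sum over $I_0^2$, plus $C(\lambda L)^2$ times the part of~(\ref{gsr}) in that layer. In some layer
$1\le r\le\lambda w$ this part is at most $C\|G\|_+^2/(\lambda w)$. The passage from that layer to $r=0$ costs
$C\lambda w\|\nabla_rG\|^2$. This proves~(\ref{trace}).

\emph{Step 4: a first approximation.} The product $f(x_1)f'(x_1')$ corresponds to a solution $h(t,r)$ of
$i\partial_th=-c\Delta_rh$ with momenta $O(A/w)$. We normalize $\|h\|=1$ for each $K$; the estimates are uniform in $K$
and are integrated at the end. For $j,m\in\{0,1\}$,
\begin{equation}\label{hbound}
|\partial_t^j\nabla_r^mh|\le C(A^2/T)^j(A/w)^{m+1/2}.
\end{equation}
Put $\delta_1=A^4\lambda^{1/2}$. We construct $G^0$ with $(i\partial_t-\sH)G^0=\rho+\rho'$, where
\begin{equation}\label{rho}
\begin{gathered}
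\|\rho'\|\le C\delta_1/T,\qquad\|\rho\|_-+T\|\partial_t\rho\|_-\le C\delta_1/L,\\
\|(\tau-1)^j\rho\|_-\lesssim L^{-1-j},\qquad j=1,2.
\end{gathered}
\end{equation}

Suppose first that $u=u'=u_0$, and let $f$ be the packet which is initially on the left. Put
\[
G^0=\big(h(t,-|r|)-h(t,|r|)\big)u_0(y)u_0(y').
\]
Up to negligible tails this is the symmetrized product before the crossing, and minus the symmetrized product after it.
The error~(\ref{static}) goes into $\rho'$. What remains is
\[
\rho=2\chi G^0+2c\,G^0(t,1,y,y')\,1_{\{r=0,\ y\ne y'\}} .
\]
The first term has dual norm at most $2\|\chi G^0\|\lesssim L^{-3/2}$. By~(\ref{trace}) and~(\ref{hbound}), the second
has dual norm at most $CA^{3/2}(\lambda\log L)^{1/2}/L$.

In the other cases let $G^1=h(t,r)u(y)u'(y')+h(t,-r)u'(y)u(y')$ off the diagonal, and put
\[
G^0=G^1-\Theta^1,\qquad\Theta^1=G^1\,1_{\{|r|=1\}}\,(1-w|y-y'|/L)_+ .
\]
Then $\chi G^0=0$. If one of $u,u'$ is $u_0$, then $\Theta^1=0$. For wide modes $U=0$ on the support of $\Theta^1$, and
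$\sum_y|u(y)u'(y+m)|^2\le C\lambda/L$ for every $m$. Therefore
\[
\|\Theta^1\|^2\le CA\lambda/w^2,\qquad\|\sP\Theta^1\|_-^2\le\ip{\Theta^1}{\sP\Theta^1}\le CA\lambda/L^2 .
\]
We take $\rho=\sP\Theta^1-2c\,h(t,0)u(y)u'(y)\chi$. The last term comes from the deleted diagonal and has norm
$\tO(L^{-3/2})$, which also bounds its dual norm. The rest $\rho'$ has three parts. These are the error~(\ref{static}),
the term $-(i\partial_t+T^{-1})\Theta^1$, and the effect of the blocked vertical jumps. The last has modulus
$2|h(t,0)\nabla u\nabla u'|$ on vertically adjacent pairs. The second and third parts have norm $o(1)/T$.

In both cases a time derivative costs a factor $CA^2/T$. The operator $\tau-1$ acts only on the smooth factor
$u(y)u'(y')$ and gains $\tO(1/L)$. Since $\log L\le A$, we obtain~(\ref{rho}).

\emph{Step 5: the correction.} Put $\Theta=\sQ^{-1}\rho$ and $G=G^0+\Theta$. By~(\ref{norms}), (\ref{inverse})
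and~(\ref{rho}), $\|\Theta\|+T\|\partial_t\Theta\|\le C\delta_1$. Moreover
\[
(i\partial_t-\sH)G=\rho'+(i\partial_t+T^{-1})\Theta-C_0\chi|\tau-1|^2\Theta .
\]
The only part of $\sQ$ which does not commute with $\tau$ is the potential. Its first and second differences are
$\tO(L^{-3})$ and $\tO(L^{-4})$. Applying $\tau-1$ once and twice to $\sQ\Theta=\rho$, we get
$\|(\tau-1)^j\Theta\|_+\lesssim L^{-1-j}$. The last term above is thus $\tO(L^{-3})$. We choose $\lambda$ so small that
$\delta_1\le\delta/k$. This gives the stated equation and the values at the ends of the window.

\emph{Step 6: regularity and localization.} The estimates above show that
\[
\|\nabla_rG\|\lesssim w^{-1},\qquad\ip G{H^vG}+\|\chi G\|^2+\|(\tau-1)G\|^2\lesssim L^{-2}.
\]
Since $|K-\pi|\lesssim1/w$, the bound on $\sum\|D_xF\|^2$ follows. A vertically adjacent pair is reached from the
contact set by one vertical and one horizontal jump, which gives the bound on $\sum\|a_xa_{x'}F\|^2$. The vector valued
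function $x\mapsto F(x,x+\cdot)$ has horizontal momenta in an interval of length $O(1/w)$ and vertical gradient
$\tO(1/L)$. By the one-dimensional Bernstein and Sobolev inequalities, its squared norm at any point is $\tO(1/(wL))$.

The part $G^0$ is localized in the strips by~(\ref{moments}). The source $\rho$ is a local expression in $ff'$ supported
on $|r|\le2$. Hence all its moments in $(\bar x-\bar x_j(t))/w$ and $r/w$ are bounded, where $f=f_j$. Multiplication by
$\bar x$ acts as $i\partial_K$. The repeated commutators of $\sQ$ with $\bar x/w$ and $r/w$ involve only $c\Delta_r$.
By~(\ref{norms}) they are bounded from $\|\cdot\|_+$ to $\|\cdot\|_-$ by constants which depend only on the order.
Induction with~(\ref{inverse}) bounds the moments of order $m$ of $\Theta$, and of its time derivative, by $C_mL^2$. A
smooth cutoff to the strips therefore causes an error $O(L^{-10})$.
\end{proof}

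Let $\iota_t$ be the map from the slots to the magnons which sends $\ket\emptyset,\ket+,\ket-$ in slot $j$ to the empty
strip, $f_j(t)u_1$ and $f_j(t)u_2$. For $t=0$ and $t=T$ it is an isometry up to $o(1)$.

\begin{theorem}\label{external}
There are a real admissible potential $V$, supported in $k^{-C}\le s\le1-k^{-C}$, and a piecewise smooth family of
regular vectors $\varphi_t$, $0\le t\le T$, such that
\begin{equation}\label{defect}
\int_0^T\|(i\partial_t-H-U(t))\varphi_t\|\,dt+\sum_{\rm jumps}\|\varphi_{t+0}-\varphi_{t-0}\|\le k^{-2}.
\end{equation}
The vectors $\varphi_0$ and $\varphi_T$ are the images under $\iota_0$ and $\iota_T$ of the initial and final states of
Lemma~\ref{trains}.
\end{theorem}
\begin{proof}
In each window we take $V=V_0$ and embed the qubits of all slots in $\cU$ by the same isometry. For the
gate~(\ref{gate}) it sends $e$ to $u_0$ and a vector orthogonal to $e$ to $u_1$. For the identity it sends $\ket\pm$ to
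$u_1,u_2$. If both crossing slots are occupied, we use the vectors of Lemma~\ref{collision}, extended linearly. They
realize the gate. All other magnons have the wave functions $f_j(t)u_i$.

In the intervals before, between and after the windows, Lemma~\ref{control} carries one embedding into the next. There
we use $f_j(t)u(t/T)$, where $u$ solves the continuum equation. Its Sobolev norms are $\tO(1)$ by induction on the
order.

At each time this defines a tensor product of maps into regions which are not adjacent, so that $H+U$ acts on the
factors separately. One factor has norm at most $C$, and the others have norm $1+o(1)$. Hence $\varphi_t$ is regular,
and the errors of the factors add. There are at most $J^2$ time intervals and $J$ factors, so the left side
of~(\ref{defect}) is at most $CJ^3\delta\le k^{-3}$. Finally we switch $V$ off smoothly near the ends of the intervals.
Since $\|V\|_\infty\lesssim1$, this can be done on a time scale $k^{-C}$ with an additional error at most $k^{-3}$.
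\end{proof}

\section{THE SPIN TEXTURE AND THE ROTATING FRAME}

A texture is a function $z\in\ell^2(\mathbb Z^2)$, and it defines the rotation
\[
W=\bigotimes_xW_x,\qquad W_x=(1+|z_x|^2)^{-1/2}\begin{pmatrix}1&-\bar z_x\\ z_x&1\end{pmatrix}.
\]
In these coordinates the lattice Landau--Lifshitz equation is $e(z)=0$, where
\[
e(z)_x=i\partial_tz_x+(\Delta z)_x-\sum_{|x'-x|=1}\frac{\bar z_{x'}(z_x-z_{x'})^2}{1+|z_{x'}|^2}.
\]
To leading order the Berry connection is $\vartheta_b={\rm Im}\,(\bar z_xz_{x'})$.

Let $E_2=-V/4$, and let $E_1(\eta,s)$ be a real admissible function which equals $1$ on the support of $V$ and vanishes
for $s\ge1-k^{-C}$. Put $E_j(\cdot,s',s)=e^{i(s-s')(\partial_\eta^2-1)}E_j(\cdot,s')$ and
\begin{equation}\label{z0}
z^0_x(t)=L^{-1/2}\Big(E_1\cos\frac{x_1}L+iE_2\sin\frac{x_1}L\Big),\qquad
E_j=E_j\Big(\frac{x_2}L,\frac{x_1}{2T},\frac tT\Big).
\end{equation}
Thus every part of the texture takes the required shape at the moment when the slab passes through it.

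\begin{lemma}\label{texture}
There is a texture $z(t)$, $0\le t\le T$, with $z(0)=z^0(0)$, $\|z-z^0\|_\infty\lesssim L^{-1}$ and
$\|e(z)\|_2\lesssim L^{-3}$. For $m\le2$ and $j\le1$ it satisfies
\begin{equation}\label{zbounds}
\begin{gathered}
\|\nabla^m\partial_t^jz\|_2\lesssim L^{1-m-2j},\qquad\|\nabla^m\partial_t^jz\|_\infty\lesssim L^{-1/2-m-2j},\\
\sup_{x_1}\sum_{x_2}|\nabla z|^2\lesssim L^{-2}.
\end{gathered}
\end{equation}
On the horizontal bonds which meet the slab,
\begin{equation}\label{berry}
-4\vartheta_b=T^{-1}V(x_2/L,t/T)+\tO(L^{-5/2}).
\end{equation}
\end{lemma}
\begin{proof}
The function $z^0$ is supported in $\tO(L^2)$ columns, and the Sobolev norms of $E_j$ are $\tO(1)$. Hence $z^0$
satisfies~(\ref{zbounds}) for every fixed $m$. The leading terms of $i\partial_tz^0+\Delta z^0$ cancel, and the largest
remaining term has one derivative on the cosine or sine and one on $x_1/(2T)$. Together with the nonlinear term this
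gives $\|\nabla^me(z^0)\|_2\lesssim L^{-2-m}$.

Let $z=z^0+z^1$, where $i\partial_tz^1+\Delta z^1=-e(z^0)$ and $z^1(0)=0$. Then
$\|\nabla^m\partial_t^jz^1\|_2\lesssim L^{-m-2j}$. The corresponding supremum norms are smaller by a factor $L^{-1}$,
because $\|f\|_\infty\le C(L^{-1}\|f\|_2+L\|\Delta f\|_2)$ by the Fourier transform. This proves~(\ref{zbounds}). The
function $e(z)$ is the difference of the nonlinear terms for $z^0$ and $z$, so that
$\|e(z)\|_2\lesssim L^{-3}\|z^1\|_2+L^{-2}\|\nabla z^1\|_2\lesssim L^{-3}$. On the slab $|s-s'|\le\ell/T$. Therefore
$\vartheta_b=L^{-2}E_1(\eta,s)E_2(\eta,s)+\tO(L^{-5/2})$, which is~(\ref{berry}).
\end{proof}

We can now define the initial state. It is the product state
\begin{equation}\label{initial}
\Psi=W(0)\psi_0,\qquad
\psi_0\propto\bigotimes_x\Big(\ket0+\sqrt{\frac\mu{1-\mu}}\sum_jf_j(0,x_1)u_1(x_2)\,\ket1\Big),
\end{equation}
with $\|\psi_0\|=1$. For a bond put
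\[
\alpha_b=\frac{1+\bar z_{x'}z_x}{\nu_b},\qquad\beta_b=\frac{z_x-z_{x'}}{\nu_b},\qquad\nu_b^2=(1+|z_x|^2)(1+|z_{x'}|^2).
\]
By~(\ref{zbounds}) we have $|\vartheta_b|\lesssim L^{-2}$, $|\nabla\vartheta_b|\lesssim L^{-3}$ and
$\alpha_b=1-i\vartheta_b+\tO(L^{-3})$, as well as
\begin{equation}\label{beta}
|\beta_b|\lesssim L^{-3/2},\qquad\sum_b|\beta_b|^4\lesssim L^{-3},\qquad\sum_{b\ {\rm meets\ a\ given\ column}}|\beta_b|^4\lesssim L^{-5}.
\end{equation}

\begin{lemma}\label{frame}
After multiplication by a scalar phase, $\psi_t=W(t)^+e^{-itH}\Psi$ satisfies $i\partial_t\psi_t=\cG\psi_t$ with
\[
\cG=H+\cV+\cE+(\cL+\cB+\cC+{\rm h.c.}),
\]
\[
\cV=-2\sum_b\vartheta_bj_b,\quad\cL=\sum_xl_xa_x^+,\quad\cB=\sum_b\beta_b^2a_x^+a_{x'}^+,\quad
\cC=-2\sum_b\beta_b\ket{11}\bra S_b .
\]
Here $\|l\|_2\lesssim L^{-3}$, and $\cE$ is a sum of self-adjoint site and bond terms of norm $\tO(L^{-3})$ which
annihilate the local vacuum. Moreover, for $0\le t\le T$,
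\begin{equation}\label{energy}
\ip{\psi_t}{H\psi_t}=\ip{\psi_0}{H\psi_0}+o(1)\lesssim1 .
\end{equation}
\end{lemma}
\begin{proof}
The singlet is invariant under joint rotations. Hence $W^+HW=\sum_b\ket{S_b}\bra{S_b}$ with
\[
S_b=(1\otimes W_{x'}^+W_x)S=S^\alpha-\bar\beta\ket{00}-\beta\ket{11},\qquad S^\alpha=\bar\alpha\ket{01}-\alpha\ket{10}.
\]
The part of $\ket{S_b}\bra{S_b}$ which conserves $\cN$ is $|\beta|^2+\ket S\bra S-2\vartheta_bj_b$, up to a term of
$\cE$. The part which raises $\cN$ by two is $\beta^2a_x^+a_{x'}^+$. The part which raises it by one is
\[
-\beta\ket{S^\alpha}\bra{00}-\beta\ket{11}\bra{S^\alpha}
=\beta(\alpha a_x^+-\bar\alpha a_{x'}^+)-2\beta\ket{11}\bra{S^\alpha},
\]
and replacing $S^\alpha$ by $S$ in the last term changes only $\cE$. The motion of the frame contributes
\[
-iW_x^+\dot W_x=(1+|z_x|^2)^{-1}\big({\rm Im}(\bar z_x\dot z_x)(1-2n_x)-i\dot z_xa_x^++i\dot{\bar z}_xa_x\big).
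\]
The coefficient of $n_x$ is $\tO(L^{-3})$, and the total coefficient of $a_x^+$ is $l_x=-e(z)_x/(1+|z_x|^2)$. This
proves the formula for $\cG$.

Clearly $\ip{\psi_0}{(H+\cN)\psi_0}\lesssim1$. Since $\sum_b\|S_b-S\|^2\lesssim1$ and the energy of $e^{-itH}\Psi$ is
conserved, $\langle H\rangle\lesssim1$ in the state $\psi_t$. By~(\ref{beta}) and the Cauchy--Schwarz inequality,
\[
\frac d{dt}\langle\cN\rangle\lesssim L^{-3/2}\langle\cN\rangle^{1/2}+L^{-3}\langle\cN\rangle ,
\]
so that $\langle\cN\rangle\lesssim L$. The operator $W^+HW-H-\sum|\beta_b|^2$ has the same form as $\cG-H$, except that
its linear term has $\|l\|_2\lesssim L^{-1}$. Its expectation is therefore $\tO(L^{-1/2})$. Finally
$\sum|\beta_b|^2=\|\nabla z\|_2^2+o(1)$, and the time derivative of $\|\nabla z\|_2^2$ is at most
$2\|\Delta z\|_2\|i\dot z+\Delta z\|_2\lesssim L^{-3}$ in modulus. This gives~(\ref{energy}).
\end{proof}

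The terms $\cB$ and $\cC$ have size $L^{-3/2}$ and act for the time $L^2$, so they cannot simply be dropped. We
compensate $\cB$ by the two-magnon vector
\[
\kappa=-(H+L^{-3/2})^{-1}\cB\Omega .
\]

\begin{lemma}\label{pairs}
One has $\|\kappa\|\lesssim L^{-3/4}$, $\ip\kappa{H\kappa}\lesssim L^{-3}$ and $\|\partial_t\kappa\|\lesssim L^{-11/4}$.
\end{lemma}
\begin{proof}
Let $F$ be a two-magnon vector. For each bond $(x,x')$ apply Lemma~\ref{point} to $F(x,\cdot)$ in a square of side
$\lceil L^{3/4}\rceil$ which contains $x'$ but not $x$. Summation gives
$\sum_b|F(x,x')|^2\le C\log L\,\ip F{(H+L^{-3/2})F}$. By duality and~(\ref{beta}),
$\|(H+L^{-3/2})^{-1/2}\cB\Omega\|\lesssim L^{-3/2}$. For $\partial_t\cB$ there is an additional factor $L^{-2}$
by~(\ref{zbounds}). The three estimates follow.
\end{proof}

\section{LOCAL SMOOTHING AT THE MAXIMAL VELOCITY}

The horizontal part $\cC^h$ of $\cC$ describes the real scattering of a fast magnon on the texture. It creates two
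adjacent magnons in the slab. We show that the exact state spends little time in such configurations.

\begin{theorem}\label{smoothing}
For every piecewise continuous family of regular vectors $\varphi_t$,
\[
\int_0^T|\ip{\psi_t}{\cC^h\varphi_t}|\,dt\lesssim L^{-1/24}.
\]
\end{theorem}
\begin{proof}
\emph{Step 1: a monotone observable.} Put
\[
g_x=\Big(1-\frac{e^{(x_1-2t)/\ell}}{24J}\Big)_+^4,\qquad\eps_x=1-g_x,\qquad d_x=g_x-g_{x+e_1},\qquad
M=\prod_x(1-\eps_xn_x).
\]
One has $g_x=0$ for $x_1-2t\ge L/4$. The values $\eps_x$ at sites within distance $\ell$ of each other are comparable,
and
\begin{equation}\label{weight}
g_x\eps_x\le C\ell d_x\le C'\eps_x,\qquad\partial_tg_x=d_x+d_{x-e_1}+O(\eps_x\ell^{-3}).
\end{equation}
Let $M_{\mathsf X}$ denote $M$ with the factors at the sites of $\mathsf X$ omitted. If $|\mathsf X|\le2$, then
$M_{\mathsf X}\le\exp(2-\sum\eps_xn_x)$. Consequently, whichever sets of at most two sites are omitted in the individual
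terms,
\begin{equation}\label{count}
\sum_x\eps_xn_xM_{\mathsf X}\le C,\qquad\sum_{x\ne x'}\eps_x\eps_{x'}n_xn_{x'}M_{\mathsf X}\le C .
\end{equation}

Vertical bonds of $H$ commute with $M$. A horizontal bond contributes $-d_xM_bj_b$ to $i[H,M]$. By~(\ref{weight}) it
contributes $d_xM_b(n_x+n_{x'}-(\eps_x+\eps_{x'})n_xn_{x'})$ to $\partial_tM$. By~(\ref{current}) the sum of these two
operators is $d_xD_x^+MD_x$. The remainder in~(\ref{weight}) is bounded by~(\ref{count}). Hence, in operator norm,
\begin{equation}\label{commutator}
\partial_tM+i[H,M]=\sum_xd_xD_x^+MD_x+O(\ell^{-3}).
\end{equation}

\emph{Step 2: the pairs ahead of the slab.} Let $\theta_x$ be a fixed smooth function of $(x_1-2t)/L$ which is $0$ below
$1$ and $1$ above $2$. Put $\tilde\kappa(x,x')=\theta_x\theta_{x'}\kappa(x,x')$. Cut the lattice at $x_1-2t=L/2$ into a
left and a right part. Let $\xi$ be the partial scalar product of $\psi_t$ with the vector $\Omega+\tilde\kappa$ of the
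right part, and put
\[
\mathcal F(t)=\ip\xi{M\xi}\in[0,2],\qquad\cD(t)=\sum_xd_x\|M^{1/2}D_x\xi\|^2 .
\]
Near the cut both $M$ and $\Omega+\tilde\kappa$ enforce the vacuum. Therefore $\mathcal F$ does not depend on the exact
position of the cut, and we may keep the cut fixed when we differentiate. Let $\cG_l,\cG_r$ be the terms of $\cG$ inside
the two parts. The bonds across the cut act on $M\xi\otimes(\Omega+\tilde\kappa)$ only through $\cB$, with norm
$\tO(L^{-5/2})$. Since $H\kappa=-\cB\Omega-L^{-3/2}\kappa$, we have
\[
(i\partial_t-\cG_r)(\Omega+\tilde\kappa)=-\sum_{b\ \rm right}(1-\theta_x\theta_{x'})\beta_b^2a_x^+a_{x'}^+\Omega
+\tO\big(L^{-1}\|\kappa\|+\|\partial_t\kappa\|+L^{-3}\big).
\]
The sum involves $O(L)$ columns and has norm $\tO(L^{-2})$ by~(\ref{beta}). By Lemma~\ref{pairs},
\begin{equation}\label{Fprime}
\mathcal F'=\ip\xi{(\partial_tM+i[\cG_l,M])\xi}+\tO(L^{-7/4}).
\end{equation}

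\emph{Step 3: the perturbations.} The commutator of a local term with $M$ carries a factor $O(\eps_x)$.
By~(\ref{count}) and the Cauchy--Schwarz inequality, the contributions of $\cV$, $\cE$ and $\cL$ to~(\ref{Fprime}) are
$\tO(L^{-2})$. That of $\cB$ is at most $C(\sum_{b\ \rm left}\eps_x|\beta_b|^4)^{1/2}\lesssim L^{-2}$. For $\cC$ we use
\[
\big[\ket{11}\bra S_b,M\big]=M_b\big(g_x\eps_{x'}\ket{11}\bra S-(g_x-g_{x'})\ket{11}\bra{01}\big).
\]
The second term contributes $\tO(L^{-3/2}/\ell)$. The energy of $\xi$ is $\tO(1)$ by~(\ref{energy}), so the first term
contributes $\tO(L^{-3/2}Y)$, where
\[
Y^2=\sum_bg_x^2\eps_x^2\|Ma_xa_{x'}\xi\|^2 .
\]
For horizontal bonds
\begin{equation}\label{adjacent}
g_x\|M^{1/2}a_xa_{x'}\xi\|^2\le\|M^{1/2}D_x\xi\|^2 ,
\end{equation}
so their part of $Y^2$ is at most $C\ell\cD$. For vertical bonds we insert the identity
\[
a_x=i^ja_{x-je_1}+\sum_{h=1}^ji^{h-1}D_{x-he_1}
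\]
and average over $1\le j\le m$, where $m=\lceil L^{1/2}\rceil\le\ell$. Their part of $Y^2$ is at most
\[
\frac Cm\sum_x\sum_{j\le m}\eps_x^2\|Ma_{x+e_2}a_{x-je_1}\xi\|^2
+Cm\sum_x\sum_{h\le m}g_x^2\eps_x^2\|Ma_{x+e_2}D_{x-he_1}\xi\|^2 .
\]
The first double sum is bounded by~(\ref{count}). In the second we use $g_x\eps_x\le C\ell d_{x-he_1}$, which holds
because $g$ is nonincreasing. We also use $\sum_xg_x\eps_x\|Ma_x\chi\|^2\le C\ip\chi{M\chi}$, valid for every vector
$\chi$ by~(\ref{count}). The result is $Y^2\le C/m+Cm\ell\cD$.

Combining this with~(\ref{commutator}) and~(\ref{Fprime}), and using $L^{-3}m\ell\lesssim L^{-11/6}$, we get
\[
\mathcal F'\ge\cD-\tO\big(L^{-7/4}+L^{-3/2}(m\ell\cD)^{1/2}\big)\ge\tfrac12\cD-\tO(L^{-7/4}).
\]
Since $\mathcal F$ is bounded,
\begin{equation}\label{integral}
\int_0^T\cD(t)\,dt\lesssim L^{1/4}.
\end{equation}

\emph{Step 4: conclusion.} The vector $\cC^h\varphi_t$ has no magnons in the right part and has norm $\tO(L^{-3/2})$.
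Replacing $\psi_t$ by $\xi$ in the scalar product therefore costs $\tO(L^{-3/2}\|\kappa\|)=\tO(L^{-9/4})$. On
configurations of at most $J$ magnons in the slab one has $M\ge1/2$. On bonds which meet the slab, $g_x\ge1/2$ and
$1/d_x\lesssim\ell$. By~(\ref{adjacent}),
\[
|\ip\xi{\cC^h\varphi_t}|\lesssim L^{-3/2}(\ell\cD)^{1/2}\ip{\varphi_t}{H\varphi_t}^{1/2}\lesssim L^{-3/2}(\ell\cD)^{1/2}.
\]
By~(\ref{integral}) the time integral is $\tO(L^{-3/2}(\ell TL^{1/4})^{1/2})=\tO(L^{-1/24})$.
\end{proof}

\section{THE EXACT EVOLUTION AND THE READOUT}

\begin{theorem}\label{approx}
One has $\|\psi_T-\varphi_T\|\le Ck^{-3/4}$, where $\varphi_t$ is the family of Theorem~\ref{external}.
\end{theorem}
\begin{proof}
We identify vectors with polynomials in the commuting operators $a_x^+$, so that they can be multiplied. For factors
with $\tO(1)$ magnons, one of which has at most two, the norm of the product is at most $\tO(1)$ times the product of
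the norms. Put $\Phi=\varphi+\kappa\varphi$. Since $P_b$ is an automorphism of this algebra,
\[
H(\kappa\varphi)=(H\kappa)\varphi+\kappa H\varphi-\Xi,\qquad\Xi=\sum_b\big((1-P_b)\kappa\big)\big((1-P_b)\varphi\big).
\]
The term $(H\kappa)\varphi$ cancels $\cB\varphi$ up to $L^{-3/2}\kappa\varphi$. With $\rho=(i\partial_t-H-U)\varphi$ we
obtain
\begin{align*}
(i\partial_t-\cG)\Phi={}&\rho+\kappa\rho-\cC^h\varphi\\
&+(U-\cV)\varphi-(\cE+\cL+\cL^++\cB^++\cC^++\cC^v)\varphi\\
&+(i\partial_t\kappa+L^{-3/2}\kappa)\varphi+\kappa U\varphi-(\cG-H)(\kappa\varphi)+\Xi .
\end{align*}
We estimate the second and third lines by~(\ref{orth}) and the regularity of $\varphi$.

By~(\ref{current}) and~(\ref{berry}),
\[
\|(U-\cV^h)\varphi\|\lesssim L^{-5/2}+L^{-2}\Big(\sum_x\|D_x\varphi\|^2\Big)^{1/2}\lesssim L^{-5/2}.
\]
On vertical bonds write $j_b=i(n_{x'}-n_x)-i(n_{x'}-n_x)(1-P_b)$. Summation by parts in the first term, and the bound on
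$H^v$ in the second, give $\|\cV^v\varphi\|\lesssim L^{-3}$. The terms with $\cE,\cL,\cL^+$ are $\tO(L^{-3})$. The
operators $\cB^+$ and $\cC^+$ act only on adjacent pairs and give $\tO(L^{-3/2}L^{-2/3})$. The bound on $H^v$ gives
$\|\cC^v\varphi\|\lesssim L^{-5/2}$.

On vectors with at most $J+2$ magnons, $\cG-H$ has norm $\tO(L^{-3/2})$. Hence by Lemma~\ref{pairs} the third line
without $\Xi$ is $\tO(L^{-9/4})$. Finally
\[
\|\Xi\|\lesssim\ip\kappa{H\kappa}^{1/2}\sup_x\|a_x\varphi\|\lesssim L^{-7/3}.
\]

Thus the second and third lines are $\tO(L^{-13/6})$, and their time integral is $o(1)$. To the first line we
apply~(\ref{defect}) and Theorem~\ref{smoothing}. Since $\cG$ is symmetric and $\Phi=\varphi+o(1)$, it follows that
\[
|\ip{\psi_T}{\varphi_T}-\ip{\psi_0}{\varphi_0}|\le2k^{-2}+o(1).
\]
Let $\mu'=\mu/(1-\mu)$. Up to factors $1+o(1)$, the unnormalized product in~(\ref{initial}) has squared norm at most
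$e^{J\mu'}$ and has the scalar product $(1+\mu')^{J/2}$ with $\varphi_0$. Hence
$\ip{\psi_0}{\varphi_0}\ge1-CJ\mu^2-o(1)$. Since $J\mu^2\le k^{-3/2}$ and $\|\varphi_T\|=1+o(1)$, the theorem follows.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.} Let $R$ be the smallest rectangle which contains the supports of the
functions $f_j(T)u_2$ of the distinguished train, together with their neighbouring sites. It meets the support of no
other packet of $\varphi_T$, and $|R|\lesssim L^{5/3}$. Under $\iota_T$ the number of magnons in $R$ corresponds to the
variable $\nu$ of Lemma~\ref{trains}.

At time $T$ we have $z^0=0$ on $R$, so that $\sum_{x\in R}|z_x|^2\lesssim L^{-1/3}$. The rotation $W(T)$ therefore
changes the projection on the vacuum of $R$ by $o(1)$. By Theorem~\ref{approx} and Lemma~\ref{trains}, the probability
in~(i) is $p+O(k^{-1/2})$.

For (ii) we must exclude that the small vector $\psi_T-\varphi_T$ carries a large energy. Each packet is an approximate
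eigenvector of $H$ with eigenvalue $2$, up to $o(1)$. Hence
\[
\ip{\psi_0}{H\psi_0}\le2J\mu'+o(1),\qquad\ip{\varphi_T}{H\varphi_T}=2J\mu+o(1),
\]
and $\|H\varphi_T\|\le CJ\mu\le Ck^{1/2}N$. Put $\chi=\psi_T-\varphi_T$. By~(\ref{energy}),
\[
\ip\chi{H\chi}=\ip{\psi_T}{H\psi_T}-\ip{\varphi_T}{H\varphi_T}-2{\rm Re}\,\ip\chi{H\varphi_T}\le Ck^{-1/4}N .
\]
Now $0\le H_R\le H$ and $\ip{\varphi_T}{H_R\varphi_T}=2\,\mathbb E\nu+o(1)$. Therefore
$\ip{\psi_T}{H_R\psi_T}=2N(p+O(k^{-1/8}))$. The rotation changes this by $o(1)$, because
$\sum_{b\subset R}\|S_b-S\|^2\lesssim L^{-4/3}$. Both errors are below $\epsilon/2$ if $k\ge C\epsilon^{-8}$.

We pass to a finite square by the Lieb--Robinson bound~\cite{LR,NOS}. For an observable $O$ supported in $R$, the
Heisenberg evolutions over the time $T$ under $H$ and under $H_Q$, with free or periodic boundary conditions, differ in
norm by at most $C\|O\||R|\exp(CT-{\rm dist}(R,\partial Q))$. A square $Q$ of side $CT$ centred at $R$ is thus
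sufficient, and we keep the factors of~(\ref{initial}) which lie in $Q$.

It remains to compute these factors. The lines, the slots and the gates of section~3 are found in polynomial time. The
functions $f_j(0)$, $V$ and $z^0(0)$ are sums of polynomially many explicit integrals of fixed dimension. Their
integrands have polynomially bounded derivatives and decay rapidly outside a region of polynomial size. Riemann sums
therefore evaluate them to any inverse polynomial accuracy in polynomial time. Such an accuracy is enough, since $|Q|$
and $\|H_R\|$ are polynomial in $k$. \hfill$\square$

\section{CONCLUSIONS}

We have proved that the spin-$1/2$ Heisenberg model on the square lattice executes an arbitrary quantum circuit with
polynomial overhead. The circuit enters only through the initial directions of the spins. In particular, qubits suffice
for a universal translation invariant nearest-neighbour Hamiltonian in two dimensions. The main analytic tool is
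Theorem~\ref{smoothing}, which controls the scattering of fast magnons on a dilute background without any many-body
scattering theory.

The degrees of the polynomials are very large, and we have not tried to reduce them. The construction uses general
single-spin states and both directions of the lattice. It does not decide whether computational basis states suffice as
inputs, or whether there is a universal nearest-neighbour automaton on a chain of qubits.

\section{APPENDIX: POINT VALUES IN A RECTANGLE}

\begin{lemma}\label{point}
Let $F$ be a function on a rectangle of $a\times b$ lattice sites, $2\le a\le b$, and let $\langle F\rangle$ be its
mean. At every site $x$ of the rectangle,
\[
|F(x)-\langle F\rangle|^2\le C\log b\,\Big(\frac ab\|\nabla_1F\|^2+\frac ba\|\nabla_2F\|^2\Big),
\]
where only the bonds inside the rectangle are counted.
\end{lemma}
\begin{proof}
The quadratic form in brackets is diagonal in the basis of products of Neumann cosines, indexed by $0\le j<a$ and
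$0\le m<b$. The normalized basis functions are bounded by $2/\sqrt{ab}$, and the eigenvalues are at least
$4(j^2+m^2)/(ab)$. The Cauchy--Schwarz inequality gives the statement with the constant
$\sum_{(j,m)\ne(0,0)}(j^2+m^2)^{-1}\le C\log b$.
\end{proof}

\end{document}
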